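\documentclass[12pt]{amsart}
\usepackage{amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{pro}[theorem]{Proposition}
\numberwithin{equation}{section}

\def\C{{\mathbb{C}}}
\def\R{{\mathbb{R}}}
\def\bb{{\mathbf{b}}}
\def\rmax{\widetilde{\max}}

\begin{document}

\title[Negative curvature without holomorphic functions]
{Contractible K\"ahler manifolds with negative bisectional curvature
and no holomorphic functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In every dimension $n\ge2$ we construct a contractible, complete K\"ahler
manifold with holomorphic bisectional curvature at most $-1$ on which all
holomorphic functions are constant. For $n\ge3$ it is diffeomorphic to
$\R^{2n}$. In particular, Problem 35 of Yau has a negative answer also for
manifolds without compact analytic subsets of positive dimension. In this
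class we also give simply connected, non Stein examples with pinched
bisectional curvature.
\end{abstract}

\maketitle

\section{Introduction}

Let $M$ be a complete, simply connected K\"ahler manifold. By a theorem of
H.~Wu, if its sectional curvature is non positive, then $M$ is Stein
(see \cite{GrWu}). Problem 35 in the list of S.-T.~Yau (\cite{Yau}) asks
whether the same conclusion holds when the holomorphic bisectional curvature
is negative.

J.-P.~Mohsen (\cite{Moh}) found compact counterexamples. Non compact ones
were obtained by Hanyu Wu and Bo Yang as vector bundles over these
(see \cite{Xia}, Sect.\,1.1). Recently W.~Xia (\cite{Xia}) constructed a
non compact surface with pinched negative bisectional curvature which is
simply connected and fibers properly over $\C$. All these manifolds are
holomorphically convex, and they fail to be Stein only because they contain
compact analytic subsets of positive dimension. The case of manifolds
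without such subsets, in dimension at least three, is raised in a recent
commentary on Yau's list and is left open in \cite{Xia}, Sect.\,4.

A contractible K\"ahler manifold has no such subsets, since its K\"ahler form
is exact. Our main result shows that, even in this case, negative
bisectional curvature does not produce a single non constant holomorphic
function (Thm.\,\ref{MAIN}).

\bigskip\noindent
{\bf Theorem.} {\it For every $n\ge2$ there exists a contractible complex
manifold $M$ of dimension $n$, with a complete K\"ahler metric of holomorphic
bisectional curvature $\le-1$, on which all holomorphic functions and all
continuous plurisubharmonic functions are constant. For $n\ge3$ the manifold
$M$ is diffeomorphic to $\R^{2n}$.}

\bigskip
We obtain no lower bound for the curvature of this metric, and for $n=2$ we
do not determine the diffeomorphism type of $M$. For pinched metrics a
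simpler argument gives the following (Thm.\,\ref{PINCHED}).

\bigskip\noindent
{\bf Theorem.} {\it For every $n\ge2$ there exists a simply connected,
holomorphically separable, non Stein manifold of dimension $n$ with a complete
K\"ahler metric whose holomorphic bisectional curvature lies between two
negative constants.}

\bigskip
Without curvature conditions, complex structures on $\R^{2n}$ with only
constant holomorphic functions are known (\cite{DiSi}, \cite{BoFo}). We also
recall that the preprint \cite{Ope} gives, in some large dimension, a
complete, simply connected K\"ahler manifold of sectional curvature $\le-1$
with only constant {\it bounded} holomorphic functions. That manifold is
Stein by Wu's theorem.

The manifold of the first theorem is an increasing union of Stein domains in
which the hulls of small open sets keep growing. This scheme goes back to
J.\,E.~Forn{\ae}ss (\cite{For}) and E.\,F.~Wold (\cite{Wol}), and
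L.~Boc~Thaler and F.~Forstneri\v c (\cite{BoFo}) used it in order to remove
all holomorphic functions. The difficulty here is to enlarge a hull while
keeping both the metric and the contractibility. We first close up a curve
through two given points to a compact curve of high genus, along which the
metric extends. Then we cut this curve at three points and join the three
ends by a Hartogs domain. This destroys the homology class of the curve.
However, a Cantor set of nearby sheets survives, and it is enough for the
maximum principle.

\medskip
Section 2 contains the extension lemmas for negatively curved metrics.
The compact curve is constructed in Section 3 and is cut open in Section 4.
The two theorems are proved in Sections 5 and 6.

\section{Preliminaries}

We write $dd^c=i\partial\bar\partial$ and identify a real $(1,1)$-form
$\omega=i\sum g_{jk}\,dz_j\wedge d\bar z_k$ with the Hermitian form
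$\omega(X)=\sum g_{jk}X_j\bar X_k$. In local coordinates set
$$Q_\omega(X,Y,Z):=\frac{\partial^2}{\partial t\,\partial\bar t}\Big|_{t=0}
\ \omega_{p+tX}(Y+tZ)\,.$$
This is linear in $\omega$. If $\omega$ is K\"ahler, its curvature tensor at
$p$ satisfies
\begin{equation}\label{MIN}
-R(X,\bar X,Y,\bar Y)=\min_Z\,Q_\omega(X,Y,Z)\,,
\end{equation}
and its bisectional curvature is $R(X,\bar X,Y,\bar Y)/(\omega(X)\omega(Y))$.

A closed, real $(1,1)$-form is called {\it admissible} at $p$ if it is
positive at $p$ and all its bisectional curvatures at $p$ are $<-1$.
Admissibility on a compact set extends to a neighborhood and persists under
$C^4$-small changes of the potentials. By the Gauss equation, it is preserved
under pull-back by holomorphic immersions. On a Riemann surface,
$e^u\,i\,dw\wedge d\bar w$ is admissible if and only if $u_{w\bar w}>e^u$.

A {\it regularized maximum} with parameter $\varepsilon$ is a smooth, convex
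function $\rmax$ on $\R^2$, with non negative partial derivatives of sum $1$,
such that $\max\le\rmax\le\max+\varepsilon$, and $\rmax=\max$ whenever the two
arguments differ by at least $\varepsilon$ (\cite{Dem}, Lemma I.5.18).

All strictly pseudoconvex domains below are compact, with smooth boundary, and
all objects on them are defined on a neighborhood. Such a domain $D$ is a
{\it Stein domain} if it has a strictly plurisubharmonic defining function.
In that case Morse theory shows that $\pi_1(\partial D)\to\pi_1(D)$ is
surjective if $\dim D\ge2$ and bijective if $\dim D\ge3$. We use the following
classical results.

\begin{theorem}\label{GRAUERT}{\rm(\cite{Gra})}
Let $D$ be a strictly pseudoconvex domain and let $T$ be the union of its
compact, irreducible analytic subsets of positive dimension. Then there is a
holomorphic map $D\to\C^N$ which is an injective immersion on $D\setminus T$.
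If $T$ is empty, then $D$ is a Stein domain.
\end{theorem}

\begin{theorem}\label{HANDLES}
{\rm(\cite{Eli}; see also \cite{FoKo}, \cite{CiEl}, Ch.\,8)}
Let $D$ be a strictly pseudoconvex domain of dimension $n\ge2$ with real
analytic boundary and let $\gamma_1,\dots,\gamma_m$ be loops in $\partial D$.
Then a neighborhood of $D$ embeds in an $n$-dimensional complex manifold
containing disjoint, totally real $2$-discs $\Delta_j$, attached to $D$ along
loops freely homotopic to the $\gamma_j$ in $\partial D$, such that
$D\cup\bigcup\Delta_j$ has a basis of regular neighborhoods which are strictly
pseudoconvex domains.
\end{theorem}

No framing is prescribed here, so the case $n=2$ is not exceptional.

\begin{theorem}\label{KLEMBECK}{\rm(\cite{Kle}; \cite{ChYa}, Sect.\,1)}
Let $\rho$ be a defining function of a strictly pseudoconvex domain $D$ which
is strictly plurisubharmonic near $\partial D$. Then the metric
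$-dd^c\log(-\rho)$ is complete towards $\partial D$ and its curvature tensor is
asymptotic to that of the ball. Moreover, every point near $\partial D$ is
the center of a holomorphic chart, defined on the unit ball, in which the
metric is uniformly equivalent to the Euclidean one and has uniformly bounded
derivatives of each order.
\end{theorem}

Next we prove three extension lemmas. The first one uses the ansatz of
E.~Calabi (\cite{Cal}). For a Hermitian holomorphic line bundle $L$ with a
local holomorphic frame $e$ we set $\theta_L:=dd^c\log|e|_L^2$.

\begin{lem}\label{TUBE}
Let $L$ be a Hermitian holomorphic line bundle over a K\"ahler manifold
$(B,\omega)$ and let $K$ be a smooth function on $B$. Assume that at $p\in B$
the bisectional curvature is $\le-1-\delta$, with $\delta>0$, and that
$\theta_L\ge2\omega$ and $(2K-1)\delta>4$ at $p$. Then, for every $q$, the form
$$\omega+dd^c\big(|t|_L^2+K|t|_L^4\big)$$
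on the total space of $L^{\oplus q}$ is admissible at the point $p$ of the
zero section.
\end{lem}

\begin{proof}
Choose coordinates $w$ centered at $p$ and a frame with
$|e|_L^2=1+\theta_L(w)+O(|w|^3)$. Up to terms of order five, the added potential
is $|t|^2+\theta_L(w)|t|^2+K(p)|t|^4$. Decompose $X=(X_0,X')$ and $Y=(Y_0,Y')$
in base and fiber components and let $a,b,c,d$ be the lengths of
$X_0,Y_0,X',Y'$. Then
\begin{align*}
-R(X,\bar X,Y,\bar Y)&=-R_\omega(X_0,\bar X_0,Y_0,\bar Y_0)
+|X_0\otimes Y'+Y_0\otimes X'|^2_{\theta_L}\\
&\qquad+2K\big(c^2d^2+|\langle X',Y'\rangle|^2\big)\\
&\ge(1+\delta)a^2b^2+2(ad-bc)^2+2Kc^2d^2\,.
\end{align*}
The last expression exceeds $(a^2+c^2)(b^2+d^2)$ by
$$\delta a^2b^2-4abcd+(2K-1)c^2d^2+a^2d^2+b^2c^2\,,$$
which is positive for $X,Y\neq0$.
\end{proof}

In particular, let $dd^c\psi$ be admissible on a compact set $B\subset\C^n$ and
let $\kappa$ and $K$ be large constants. Then the function
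\begin{equation}\label{XI}
\Xi(\zeta,\tau):=\psi(\zeta)+e^{\kappa|\zeta|^2}|\tau|^2
+Ke^{2\kappa|\zeta|^2}|\tau|^4\,,\qquad\tau\in\C^q,
\end{equation}
is the potential of an admissible form near $B\times\{0\}$.

\begin{lem}\label{DISCS}
Let $D$ and $\Delta=\bigcup\Delta_j$ be as in Theorem \ref{HANDLES} and let
$\psi$ be a smooth function on $D$ such that $dd^c\psi$ is positive
{\rm(}respectively admissible{\rm)} on $\partial D$. Then $\psi$ extends to a
neighborhood of $D\cup\Delta$ so that $dd^c\psi$ is positive
{\rm(}respectively admissible{\rm)} on $\Delta$.
\end{lem}

\begin{proof}
Extend $\psi$ smoothly. The required property then holds on a neighborhood
$U$ of $\partial\Delta$. Let $q$ be the squared distance from a slightly larger
union of discs. Since $\Delta$ is totally real, $dd^cq>0$ on $\Delta$. Choose
cut-off functions $\chi,\chi'\ge0$ vanishing near $D$, with $\chi=1$ near
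$\Delta\setminus U$ and $\chi'=1$ near the support of $\chi$. Consider
$$\psi+K\chi q+K'\chi'q^2\,.$$
On $\Delta$ one has $dd^c(\chi q)=\chi\,dd^cq$, so the Levi form is positive
there for $K$ large. The last term does not change the $3$-jet of the potential
on $\Delta$, and it increases $-R(X,\bar X,Y,\bar Y)$ by
$$K'\chi'\,\partial_X\partial_{\bar X}\partial_Y\partial_{\bar Y}\,q^2
\ \ge\ 2K'\chi'\,dd^cq(X)\,dd^cq(Y)\,.$$
Thus it is enough to take $K'$ large.
\end{proof}

\begin{lem}\label{COMPLETE}
Let $\omega$ be admissible on a Stein domain $W$ with strictly plurisubharmonic
defining function $\rho$ and set $h:=-dd^c\log(-\rho)$. Then, for all small
$\varepsilon>0$, the form $\omega+\varepsilon h$ is complete and admissible on
the interior of $W$.
\end{lem}

\begin{proof}
By Theorem \ref{KLEMBECK} the metric $h$ is complete and there is $c>0$ such
that $Q_h(X,Y,Z)\ge c\,h(X)h(Y)$ near $\partial W$. Since
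$h\ge dd^c\rho/|\rho|$, we may assume that $\omega\le ch/4$ there. For
$\varepsilon<c/2$ and $X,Y\ne0$ it follows that
$$Q_{\omega+\varepsilon h}(X,Y,Z)>\omega(X)\omega(Y)+\varepsilon c\,h(X)h(Y)
\ge(\omega+\varepsilon h)(X)\,(\omega+\varepsilon h)(Y)\,.$$
By (\ref{MIN}) this gives admissibility near $\partial W$. On the remaining
compact set $\varepsilon h$ is a small perturbation.
\end{proof}

\section{Closing up a curve}

In this section and in the next one, $W$ is a contractible Stein domain of
dimension $n\ge2$, the form $\omega$ is admissible on $W$, and $a$, $o$ are
distinct interior points of $W$.

\begin{pro}\label{CURVE}
A neighborhood of $W$ embeds in an $n$-dimensional complex manifold $V$ with the
following properties.

\medskip\noindent
{\rm(i)} There is a smooth, compact, connected curve $C\subset V$ through $a$ and
$o$. A neighborhood of $C$ is identified with a neighborhood of the zero
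section of $L^{\oplus(n-1)}$, for some line bundle $L$ over $C$.

\medskip\noindent
{\rm(ii)} There is a set $P=\{p_0,p_+,p_-\}\subset C\setminus W$ such that
$\omega|_W$ extends to an admissible form $\tilde\omega$ on the complement $V'$
of the three fibers over $P$. In suitable bundle coordinates $(x,t)$ centered
at $p_i$ one has
$$\tilde\omega=dd^c(\psi_i\circ\Theta_i)\,,\qquad\Theta_i(x,t)=(x^N,t)\,,$$
where $N\ge5$, $\psi_i(\zeta)=O(|\zeta|^2)$ and $dd^c\psi_i$ is admissible at
$0\in\C^n$.

\medskip\noindent
{\rm(iii)} There is a smooth function $\Phi\ge0$ on $V'$ which vanishes on
$C\setminus P$, is smaller than $1$ on $W$ and is strictly plurisubharmonic where
it is positive. The set $\Omega:=\{\Phi\le1\}$ is relatively compact in $V$ and
$d\Phi\ne0$ on $\{\Phi=1\}$. Over a punctured disc around $p_i$ one has
\begin{equation}\label{HORN}
\Phi=|x|^{-2\nu}|t|^2e^{\beta_i(x)+\beta|t|^2},
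\end{equation}
with $\nu\ge5$ an integer, $\beta_i$ smooth and $\beta>0$. There, $\Omega$
consists of all points of the bundle at which this expression is $\le1$.

\medskip\noindent
{\rm(iv)} There is a compact, connected, bordered surface $\Sigma\subset C$ with
$P$ in its interior, such that the fibers of $\Omega$ over $\Sigma\setminus P$
are star-shaped. The map $\Omega\to(\Sigma\setminus P)/\partial\Sigma$, which is
the projection over $\Sigma\setminus P$ and is constant elsewhere, is a homotopy
equivalence.
\end{pro}

\begin{proof}
Let $W=\{\rho\le0\}$, with $\rho$ strictly plurisubharmonic. On a contractible
Stein neighborhood of $W$ write $\omega=dd^c\psi$.

\medskip\noindent
{\it Step 1. A bordered curve.}
Let $z=(z_1,\dots,z_{n-1})$ consist of generic linear combinations of finitely
many generators of the ideal of $\{a,o\}$. By Sard's theorem $0$ is a regular
value of $z$. Thus $A:=z^{-1}(0)$ is a smooth, possibly disconnected, curve
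through $a$ and $o$. After enlarging $W$ slightly and rescaling $\rho$ and $z$,
we may assume that the data are defined on the compact set $\{\rho\le1\}$, that
$\omega$ is admissible and $|z|<1$ there, and that neither $\rho$ nor $\rho|_A$
has critical values in $[0,1]$.

By \cite{DoGr} a neighborhood of $A$ retracts holomorphically onto $A$.
Together with $z$, the retraction identifies it, after shrinking, with a
neighborhood of $A\times\{0\}$ in $A\times\C^{n-1}$. Choose a vector field $\xi$
on $\{0\le\rho\le1\}$ with $\xi\rho>0$ which, near $A$, is the horizontal lift of
a vector field on $A$. In particular $\xi z=0$ near $A$.

Approximate the $r\ge1$ circles of $A\cap\{\rho=1/2\}$ by real analytic ones.
Near each of them choose a holomorphic coordinate $w$ on $A$ in which the
circle is $\{|w|=1\}$ and $\xi|w|>0$. Set $s:=\delta_0^{-1}\log|w|$. For
$\delta_0$ small we obtain $r$ disjoint annuli $\{-5\le s\le6\}$ on which
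$1/4<\rho<3/4$ and $\xi s>0$. Let $A_0$ be the relatively compact open part of
$A$ which contains $A\cap W$ and is bounded by the circles $\{s=3\}$.

\medskip\noindent
{\it Step 2. Splitting the metric.}
On each annulus let $\Xi(w,z,t)$ be the function (\ref{XI}) associated with
$\psi$, where $\zeta=(w,z)$ and $\tau=t\in\C^{n-1}$. Restrict it to the graph
$t=w^mz$. For every $m$ the restriction is the potential of a form which is
admissible along $\{z=0\}$.

Let $m\to\infty$. Over $\{-2\le s\le-1\}$, in the coordinates $(w,z)$, this
potential converges in $C^\infty$ to $\psi$. Over $\{1\le s\le2\}$, in the
coordinates $(w,t)$, it equals $\Xi(w,w^{-m}t,t)$ and converges in $C^\infty$ to
\begin{equation}\label{SPLIT}
\psi(w,0)+e^{\kappa|w|^2}|t|^2+Ke^{2\kappa|w|^2}|t|^4\,.
\end{equation}
Both limits define admissible forms along the annulus. Fix $m$ large and
interpolate with cut-off functions on these two zones. We obtain a form which
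is admissible along $A_0$, equals $\omega$ up to $s=-2$, and has potential
(\ref{SPLIT}) for $s\ge2$.

\medskip\noindent
{\it Step 3. The cap.}
Let $S_0$ be a compact Riemann surface of genus two with an admissible metric
$\omega_0$. Choose $r$ disjoint coordinate discs $\{|\zeta|<2\}$ and three points
outside their closures. For every prime $N\ge5$ there are $r+3$ non zero
residues modulo $N$ with sum zero. Hence there is a connected cyclic covering
$S\to S_0$ of degree $N$, totally ramified over the $r$ centers and the three
points, and unramified elsewhere. Let $P$ be the preimage of the three points.
Near each $p_i\in P$ the covering is given by $x\mapsto x^N$.

On the disc of $S$ over $\{|\zeta|<2\}$ choose a coordinate $w$ with
$\zeta=(e^{-5\delta_0}w)^N$ and define $s$ as before. As $N\to\infty$, the
density of the pull-back of $\omega_0$ tends to $0$ on $\{s=4\}$ and to $\infty$
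on $\{s=5\}$. Transplant $\omega|_A$ by means of $w$, fix $N$ large, and on
$\{4\le s\le5\}$ take a regularized maximum of the logarithms of the two
densities. If the parameter is small, the inequality $u_{w\bar w}>e^u$ is
preserved. This gives a form $\omega_S$ on $S\setminus\bigcup\{s\le2\}$ which is
admissible off $P$, equals $\omega|_A$ for $s\le4$ and is the pull-back of
$\omega_0$ beyond $s=5$.

Choose a smooth real $2$-form $\theta$ on $S$ such that
$$\theta=\kappa\,dd^c|w|^2\ \hbox{ on the discs }\{s\le3\}\,,\qquad
\theta=\kappa'\,dd^c|x^N|^2\ \hbox{ near }P\,,$$
and $\theta\ge2\omega_S$ wherever $\omega_S$ is defined. This is possible since
$\kappa$ was taken large and $\kappa'$ is at our disposal. By adding a
non negative form with small support we arrange that $\int_S\theta$ is an
integer multiple of $2\pi$. Then $\theta=\theta_L$ for some Hermitian line
bundle $L$ over $S$. It has holomorphic frames of squared norm $e^{\kappa|w|^2}$
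on the discs $\{s<3\}$, and of squared norm $e^{\kappa'|x^N|^2}$ near $P$.

Extend the constant $K$ to a smooth function which increases on
$\{3\le s\le4\}$ and is a large constant beyond. By Lemma \ref{TUBE} the form
$$\omega_S+dd^c\big(|t|_L^2+K|t|_L^4\big)$$
on $L^{\oplus(n-1)}$ is admissible along the zero section off $P$. Near $P$ it has
the form required in (ii), by the same lemma applied on $S_0$. Over
$\{2<s<3\}$ it has potential (\ref{SPLIT}).

Glue $A_0$ and $S\setminus\bigcup\{s\le2\}$ along the annuli $\{2<s<3\}$. Since
$A$ has no compact components, the resulting compact curve $C$ is connected.
Glue the trivial bundle over $A_0$ to $L$ by $t=w^mz$, and keep the notation $L$.
Let $V$ be the union of $\{\rho<1/5\}$ and of a thin tube around $C$ in
$L^{\oplus(n-1)}$, whose part over $A_0$ is identified with a subset of
$\{\rho<1\}$ as in Step 1. After shrinking $V$ around $W\cup C$, properties (i)
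and (ii) hold. Let $\Sigma$ be the part of $C$ beyond the circles $\{s=-4\}$.

\medskip\noindent
{\it Step 4. The function $\Phi$.}
Let $\sigma_1$ be a smooth function on $C$ which equals $\rho$ up to $s=0$ and is
$\ge1/4$ on $\Sigma$. On the part of $C$ beyond $s=-1$ consider the sum of the
three Green functions with poles $-\log|x|^2$ at $P$, and add a small multiple
of a strictly subharmonic function with zero boundary values. By the Hopf lemma
the result $g$ is positive. Let $\chi_0\ge0$ be smooth and convex, zero near
$0$, with slope $1$ at all values taken by $g$ beyond $s=0$. Then for a large
integer $\ell$ the function
$$\sigma:=\sigma_1+\ell\,\chi_0(g)$$
is strictly subharmonic on $C\setminus P$, equals $\rho$ up to $s=-1$ and is
$\ge1/4$ on $\Sigma\setminus P$. Moreover $\sigma+\ell\log|x|^2$ is smooth and
strictly subharmonic near $P$.

Fix a smooth Hermitian norm $\|\cdot\|$ on $L$ such that $\|t\|=|z|$ up to
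$s=-1$ and $\|t\|=|t|$ near $P$. Let $\chi$ decrease from $1$ to $0$ on
$\{-3\le s\le-2\}$ and let $\chi'$ increase from $0$ to $1$ on
$\{-4\le s\le-3\}$. On the tube set
$$\tilde\rho:=\chi\rho+(1-\chi)\sigma+B\chi'\|t\|^2\,,$$
and on $\{\rho<1/5\}$ set $\tilde\rho:=\rho$ and $\|t\|:=|z|$. The form
$dd^c\tilde\rho$ extends smoothly to $V$, and for a large constant $B$ it is
positive on $W\cup C$. Shrink $V$ so that it is uniformly positive on $V$ and
$\tilde\rho\ge1/5$ over $\Sigma$. For a large integer $k$ define
$$\Phi:=\|t\|^2e^{k\tilde\rho}\,.$$
Since $dd^c\log\|t\|^2$ is bounded from below, $\log\Phi$ is strictly
plurisubharmonic where $\Phi>0$. Clearly $\Phi<1$ on $W$, and (\ref{HORN}) holds
with $\nu=k\ell$. For $k$ large, $\Omega$ lies in any prescribed neighborhood of
$W\cup C$.

Over $\Sigma$ the set $\Omega$ is contained in $\{\|t\|\le e^{-k/10}\}$. There the
derivative of $\log\Phi$ along the radial vector field of the fibers is
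$2+k\,O(\|t\|)>0$. Hence the boundary is smooth and the fibers are star-shaped.

Let $\Omega_0$ be the closure of the remaining part of $\Omega$. The function
$\xi\log|z|^2$ is bounded, since it vanishes near $A$. So for $k$ large one has
$\xi\log\Phi>0$ on $\Omega_0\cap\{\rho\ge0\}$, off $A$. Thus the boundary is smooth
also here, and the flow of $-\xi$ retracts $\Omega_0$ onto $W$. It follows that
$\Omega_0$ is contractible. Collapsing it and contracting the fibers gives (iv).
\end{proof}

\section{Surgery along three fibers}

The aim of this section is the following.

\begin{pro}\label{SURGERY}
Let $U\subset W$ be an open neighborhood of $o$. Then there is a contractible
Stein domain $W'$, containing $W$ in its interior, such that

\medskip\noindent
{\rm(i)} $\omega|_W$ extends to an admissible form on $W'$,

\medskip\noindent
{\rm(ii)} the interior of $W'$ contains a compact set $\mathcal K\ni a$ such that
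every plurisubharmonic function defined near $\mathcal K$ attains its maximum
over $\mathcal K$ at a point of $U$.
\end{pro}

We first describe the piece to be inserted. Let $\bb=(1,0,\dots,0)\in\C^{n-1}$.
On $\C^*\times\C^{n-1}$ consider
$$\varphi(u,c):=\frac{|c-\bb|^2\,|c+\bb|^2\,(1+|u|^2+|c|^2)}{|u|^6}\,,\qquad
H:=\{\varphi\le1\}\,.$$
We use three systems of coordinates $(y,v)$, labelled by $0$, $+$, $-$ and given by
$$(y,v)=\Big(\frac1u\,,\frac cu\Big)\qquad\hbox{and}\qquad
(y,v)=\Big(u\,,\frac{c\mp\bb}{u^3}\Big)\,.$$

\begin{lem}\label{HARTOGS}
The function $\varphi$ is strictly plurisubharmonic and has no critical points
where it is positive. The projection $u:H\to\C^*$ is a homotopy equivalence.
Moreover, there exist $y_0,v_0\in(0,1/2)$ such that

\medskip\noindent
{\rm(i)} the part of $H$ outside $\{y_0<|u|<1/y_0\}$ is contained in the three
disjoint ends $E_i=\{\,0<|y|\le y_0,\ |v|<2\,\}$,

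\medskip\noindent
{\rm(ii)} on each $E_i$ one has $\varphi\le1/4$ for $|v|\le v_0$, and $\varphi$ has
positive radial derivative in $v$ wherever $\varphi\ge1/4$.
\end{lem}

\begin{proof}
The function $\log\varphi$ is the sum of $\log(1+|u|^2+|c|^2)$ and of
plurisubharmonic functions. For $c\ne\pm\bb$, the function $\varphi$ has negative
derivative in $|u|$ and decreases from $\infty$ to $0$. So
$H=\{|u|\ge r(c)\}$ with $r\ge0$ continuous, which gives the first two
assertions.

In the three coordinate systems $\varphi$ equals
$$|v-y\bb|^2|v+y\bb|^2(1+|y|^2+|v|^2)\,,\qquad
|v|^2\,|y^3v\pm2\bb|^2\,(1+|y|^2+|y^3v\pm\bb|^2)\,.$$
The first formula gives (i) for large $|u|$. For small $|u|$, note that
$|c-\bb||c+\bb|\le|u|^3$ on $H$ and that one of the two factors is $\ge1$.
Finally, the above functions are smooth across $y=0$, where they equal
$|v|^4(1+|v|^2)$ and $8|v|^2$. This gives (ii).
\end{proof}

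\noindent
{\it Proof of Proposition \ref{SURGERY}.}
We use the notation of Proposition \ref{CURVE}.

\medskip\noindent
{\it Step 1. Coordinates near $P$.}
Let $\Xi_i(\zeta,\tau)$, with $\tau\in\C^n$, be the function (\ref{XI}) associated
with $\psi_i$. Choose the same $\kappa$ and $K\ge1$ for the three points, so that
$dd^c\Xi_i$ is admissible on $O\times O$ for some neighborhood $O$ of $0\in\C^n$.
By (\ref{HORN}) one has $t\to0$ on $\Omega$ as $x\to0$. Thus, after rescaling the
coordinate $x$ without changing the map $\Theta_i$, we may assume that the local
descriptions in Proposition \ref{CURVE} hold over three disjoint discs
$\{|x|<2\}\subset\Sigma$ and that $\Theta_i(\Omega\cap\{|x|\le1\})\subset O$.

By the Weierstrass theorem on the open Riemann surface $C\setminus\{o\}$, there
is a holomorphic section $e$ of $L$ over it with divisor
$$a+\nu p_0+(\nu+4)(p_++p_-)\,.$$
Define new fiber coordinates $v\in\C^{n-1}$ by
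$$t=x\,e\,v\ \hbox{ near }p_0\,,\qquad t=x^{-3}e\,v\ \hbox{ near }p_\pm\,.$$
In each case $t$ equals $x^{\nu+1}v$ times a unit. Hence, in the coordinates
$(x,v)$, the map $\Theta_i$ is holomorphic and vanishes to order at least five
along $x=0$. Regard $\Phi$ as defined for all $v$ by (\ref{HORN}). It has positive
radial derivative in $v$ where $v\ne0$, and for $|x|\le1$, $|v|\le2$ one has
\begin{equation}\label{BOUNDS}
C_0|x|^2|v|^2\le\Phi\le C_1|x|^2|v|^2\,.
\end{equation}
Multiplying $e$ by a large constant makes $C_0$ as large as we wish. So we may
assume that
\begin{equation}\label{THIN}
1/2\le|x|\le1\ \hbox{ and }\ \Phi\le2\qquad\hbox{imply}\qquad|v|\le v_0\,.
\end{equation}
All these data are now fixed. The only remaining parameter is a small
$\eta>0$.

\medskip\noindent
{\it Step 2. The domain.}
For $i=0,+,-$ identify the {\it neck}
$$N_i=\{\,\eta/y_0\le|x|\le1,\ |v|<2\,\}$$
with the subset $\{\eta\le|y|\le y_0\}$ of $E_i$, by setting $xy=\eta$ and keeping
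$v$. On $N_i$ let $\Psi:=\rmax(\varphi,\Phi)$, with parameter $1/4$.

On the {\it outer collar} $\{1/2\le|x|\le1\}$ one has $\varphi\le1/4$ wherever
$\Phi\le2$, by (\ref{THIN}). So $\{\Psi\le1\}$ coincides there with $\Omega$. On the
{\it inner collar} $\{y_0/2\le|y|\le y_0\}$ one has $\Phi=O(\eta^2)$ by
(\ref{BOUNDS}). So $\{\Psi\le1\}$ coincides there with $H$. Therefore the sets
$$\Omega\setminus\bigcup_i\{|x|<1\}\,,\qquad N_i\cap\{\Psi\le1\}\,,\qquad
H_0:=H\cap\{y_0\le|u|\le1/y_0\}$$
fit together to form a compact domain $D$, in the complex manifold obtained by
gluing neighborhoods of them.

Consider a point of a neck where $\Psi=1$. If one of $\varphi$, $\Phi$ is smaller
than $1/2$, then $\Psi$ equals the other one near that point. Each of the two
functions which is $\ge1/2$ is strictly plurisubharmonic and has positive radial
derivative in $v$. Hence $\Psi$ has both properties. Since $\Psi\le1/2$ for $v=0$,
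the fibers of $D$ in the necks are star-shaped. It also follows that $D$ is a
strictly pseudoconvex domain. It contains $W$ in its interior.

\medskip\noindent
{\it Step 3. The metric.}
Let $f:=(u,c)$, with values in $\C^n$. On the necks $|f|=O(1/\eta)$. So for small
$\eta$ the immersion $(\Theta_i,\eta^2f)$ maps $D\cap N_i$ into $O\times O$, and
$$F_i:=\Xi_i(\Theta_i,\eta^2f)$$
is the potential of an admissible form on $D\cap N_i$.

Let $\eta\to0$. On the outer collar, in the coordinates $(x,v)$, the map
$\eta^2f$ tends to $0$ in $C^\infty$. Hence $F_i$ tends to the potential
$\psi_i\circ\Theta_i$ of $\tilde\omega$. Interpolating between the two with a fixed
cut-off function preserves admissibility.

On the inner collar, in the coordinates $(y,v)$, the map $\Theta_i$ and its
derivatives are $O(\eta^5)$. Since $\psi_i(\zeta)=O(|\zeta|^2)$, one has
$$F_i=F+O(\eta^{10})\ \hbox{ in }C^4,\qquad\hbox{where}\quad
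F:=\eta^4|f|^2+K\eta^8|f|^4\,.$$
Interpolate between $F_i$ and $F$ on this collar and use $F$ on $H_0$. On this
fixed compact subset of $\C^n$ the resulting potential is
$$\eta^4\big(|f|^2+K\eta^4|f|^4+O(\eta^6)\big)\,.$$
Its Levi form is positive, and for Euclidean unit vectors $X$, $Y$ its
bisectional curvature is
$$-2K\big(1+|\langle X,Y\rangle|^2\big)+O(\eta^2)<-1\,.$$
Thus $\omega|_W$ extends to an admissible form on $D$.

\medskip\noindent
{\it Step 4. The set $\mathcal K$.}
Consider the Cantor set $\Lambda:=\{\sum_{j\ge0}\pm\eta^{4j}\}\subset[-2,2]$, which
satisfies
\begin{equation}\label{CANTOR}
\Lambda=(1+\eta^4\Lambda)\cup(-1+\eta^4\Lambda)\,.
\end{equation}
Fix, independently of $\eta$, a small closed disc $B_o\subset C\cap U$ around $o$
which does not contain $a$. Let $C_\eta$ be the connected open surface obtained
from $C$ by removing $B_o$ and the three discs $\{|x|\le\eta/y_0\}$. For
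$\lambda\in\Lambda$ define a {\it sheet} and an {\it annulus} by
$$S_\lambda:=\{\,t=\eta\lambda\,e(p)\,\bb\ :\ p\in C_\eta\,\}\,,\qquad
A_\lambda:=\{\,\eta<|u|<1/\eta,\ c=\lambda\bb\,\}\,.$$
In $N_0$ the sheet $S_\lambda$ is given by $v=\eta\lambda\bb/x$, that is, by
$c=\lambda\bb$. In $N_\pm$ it is given by $v=\eta\lambda x^3\bb$, that is, by
$c=(\pm1+\eta^4\lambda)\bb$. So, by (\ref{CANTOR}), in the interior of each neck
every sheet coincides with an end of an annulus, and each of the two ends of
every annulus arises in this way.

On the sheets one has $\Phi=O(\eta^2)$. In the necks this follows from
(\ref{BOUNDS}), and outside of them from the boundedness of $e$. On the annuli
$|\lambda^2-1|=O(\eta^4)$, hence $\varphi=O(\eta^8\eta^{-6})=O(\eta^2)$. Therefore
the union $\mathcal K$ of the closures of all sheets and annuli is a compact subset
of the interior of $D$. It contains $a$, since $e(a)=0$. Every point of
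$\mathcal K$ lies on a sheet, on an annulus, or over $\partial B_o$. For $\eta$
small, the points of the last kind belong to $U$.

Let $g$ be plurisubharmonic near $\mathcal K$. If its maximum over $\mathcal K$ is
attained on an annulus, then $g$ is constant on that annulus, so the maximum is
also attained on a sheet. If it is attained on a sheet, then $g$ is constant on
that sheet. By upper semicontinuity the maximum is then attained over
$\partial B_o$ as well. This proves (ii).

\medskip\noindent
{\it Step 5. The topology.}
Let $\Sigma'$ be $\Sigma$ with the three discs $\{|x|<1\}$ removed. One has
$u=x/\eta$ in $N_0$ and $u=\eta/x$ in $N_\pm$. By (iv) of Proposition \ref{CURVE},
Lemma \ref{HARTOGS} and Step 2, the domain $D$ is homotopy equivalent to the space
obtained from $\Sigma'$ by collapsing $\partial\Sigma$ to a point and attaching the
other three boundary circles to a circle $\gamma$, with degrees $1$, $-1$, $-1$.

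The connected, oriented surface $\Sigma'$ has a cell decomposition with a single
$2$-cell, whose boundary runs once along each boundary circle. After collapsing a
maximal tree, we see that $D$ is homotopy equivalent to a wedge of circles
$\gamma,\gamma_1,\dots,\gamma_l$ with one $2$-cell attached. Up to sign, the
exponent sum of $\gamma$ in the attaching word is $1-1-1=-1$.

In particular $H^2(D,\R)=0$. So the K\"ahler form of Step 3 is exact and, by
Stokes' theorem, $D$ contains no compact analytic subsets of positive dimension.
By Theorem \ref{GRAUERT} it is a Stein domain. Consequently the K\"ahler form has
a global potential.

Enlarge $D$ slightly so that its boundary is real analytic, and represent
$\gamma_1,\dots,\gamma_l$ by loops in $\partial D$. Attach totally real discs along
them by Theorem \ref{HANDLES}, and extend the potential by Lemma \ref{DISCS}. Let
$W'$ be a strictly pseudoconvex regular neighborhood on which the extended form is
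admissible. It is homotopy equivalent to the circle $\gamma$ with a $2$-cell attached
by a map of degree $\pm1$. Hence it is contractible. Being K\"ahler, it is a Stein
domain by the same argument as for $D$. \qed

\section{Manifolds without holomorphic functions}

\begin{theorem}\label{MAIN}
For every $n\ge2$ there exists a contractible complex manifold $M$ of dimension $n$
such that

\medskip\noindent
{\rm(i)} $M$ has a complete K\"ahler metric of bisectional curvature $\le-1$,

\medskip\noindent
{\rm(ii)} all continuous plurisubharmonic functions on $M$, hence all holomorphic
functions on $M$, are constant,

\medskip\noindent
{\rm(iii)} if $n\ge3$, then $M$ is diffeomorphic to $\R^{2n}$.
\end{theorem}

\begin{proof}
We construct contractible Stein domains $W_j$, each contained in the interior of the
next one, and admissible forms $\omega_j$ on $W_j$. Let $W_1$ be a closed ball inside
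the unit ball of $\C^n$, with a small multiple of the Bergman metric.

Whenever a domain $W_j$ has been constructed, choose a countable dense subset of its
interior and a countable base of non empty open sets for its interior. This gives
countably many pairs $(a,U)$, consisting of a point of the subset and a member of the
base. By a diagonal enumeration, we treat one pair at each stage, in such a way that
every pair coming from any $W_j$ is eventually treated.

Given $(W_j,\omega_j)$ and the current pair $(a,U)$, choose $o\in U\setminus\{a\}$.
Proposition \ref{SURGERY} gives a Stein domain $W'=\{\rho'\le0\}$, an admissible
extension $\omega'$ of $\omega_j$ and a compact set $\mathcal K_j$. Set
$$\omega_{j+1}:=\omega'-\varepsilon\,dd^c\log(-\rho')\,,\qquad
W_{j+1}:=\{\rho'\le-\varepsilon'\}\,.$$
First choose $\varepsilon$ as in Lemma \ref{COMPLETE}, and so small that
$\omega_{j+1}-\omega_j$ has $C^j$-norm less than $2^{-j}$ on each of $W_1,\dots,W_j$,
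with respect to norms fixed once and for all. Then choose $\varepsilon'>0$ so small
that $W_{j+1}$ is diffeomorphic to $W'$, contains $W_j\cup\mathcal K_j$ in its
interior, and the $\omega_{j+1}$-distance from $W_j$ to $\partial W_{j+1}$ is at
least $1$.

Let $M:=\bigcup W_j$. All its homotopy groups vanish, so it is contractible. The
forms $\omega_j$ increase and converge in $C^\infty$ on compact sets to a K\"ahler form
of bisectional curvature $\le-1$. For the limit metric the distance from $W_j$ to
$\partial W_{j+1}$ is at least $1$ for every $j$. Hence it is complete, proving (i).

Let $g$ be a continuous plurisubharmonic function on $M$. By (ii) of Proposition
\ref{SURGERY} one has $g(a)\le\sup_Ug$ for all the pairs $(a,U)$. Given $p,q\in M$,
choose $j$ such that both are interior points of $W_j$. Letting $a$ tend to $p$ and $U$
shrink to $q$, we obtain $g(p)\le g(q)$. Thus $g$ is constant. This applies to real
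parts of holomorphic functions, proving (ii).

If $n\ge3$, then each $W_j$ is a compact, contractible manifold of real dimension at
least six with simply connected boundary. By the $h$-cobordism theorem it is
diffeomorphic to a closed ball, and the region between $\partial W_j$ and
$\partial W_{j+1}$ is a product (\cite{Mil}, Sect.\,9). Hence $M$ is diffeomorphic to
$\R^{2n}$.
\end{proof}

\section{The pinched case}

Here we attach discs to a complex hyperbolic cusp.

\begin{theorem}\label{PINCHED}
For every $n\ge2$ there exists a simply connected, holomorphically separable,
non Stein manifold of dimension $n$ with a complete K\"ahler metric whose bisectional
curvature lies between two negative constants.
\end{theorem}

\begin{proof}
Let $T$ be an abelian variety of dimension $n-1$ and let $L$ be a Hermitian line bundle
over $T$ such that $\theta_L$ is positive and translation invariant. Identify $T$ with
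the zero section. The universal covering of $\{0<|t|_L<1\}$ is the Siegel domain
$\{{\rm Im}\,z>|w|^2\}$, on which $-\log|t|_L^2={\rm Im}\,z-|w|^2$. Thus
$$\omega_T:=-dd^c\log(-\log|t|_L^2)$$
is induced by the invariant metric of the ball. It is complete towards $T$.

Apply Theorem \ref{HANDLES} to $D=\{|t|_L\le1/2\}$ and to generators of
$\pi_1(\partial D)$, and extend $|t|_L^2$ by Lemma \ref{DISCS}. We obtain a strictly
pseudoconvex regular neighborhood $D'$ carrying a plurisubharmonic function which is
strictly plurisubharmonic off $T$. So every compact, irreducible analytic subset of $D'$
of positive dimension lies in $T$. By Theorem \ref{GRAUERT} there is a holomorphic map $F$
from $D'$ into a ball which is an injective immersion off $T$.

Let $M$ be the interior of $D'$ with $T$ removed. It is holomorphically separable. It is
simply connected, being homotopy equivalent to $\partial D$ with the discs attached. It
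has two ends, so it is not Stein, since $n\ge2$.

The pull-back $h$ by $F$ of the Bergman metric is a K\"ahler metric on $M$ with negative
bisectional curvature. By cutting off potentials, choose a closed real $(1,1)$-form
$\omega_1$ on $M$ which equals $\omega_T$ near $T$ and equals the metric of Theorem
\ref{KLEMBECK} near $\partial D'$. Outside a compact set $M_0\subset M$ one has
$Q_{\omega_1}(X,Y,Z)\ge c\,\omega_1(X)\omega_1(Y)$, for some $c>0$. Set
$\omega:=\omega_1+Bh$. For a large constant $B$ the form $\omega/B$ is $C^2$-close to $h$
on $M_0$, so $\omega$ is positive and has negative bisectional curvature there.

Outside $M_0$ one has $\omega\ge\omega_1$ and $Q_\omega\ge Q_{\omega_1}$. In particular
$\omega$ is complete. Near $\partial D'$ use the charts of Theorem \ref{KLEMBECK}, and near
$T$ use metric balls of a fixed radius in the Siegel domain. Since $F(D')$ is compact, the
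Cauchy estimates bound the coefficients of $h$ uniformly in $C^2$ in all these charts.
Hence $\omega$ has bounded curvature and is uniformly equivalent to $\omega_1$ on both ends.
Together with (\ref{MIN}), this gives the two negative bounds.
\end{proof}

\end{document}
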